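\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\covol}{\operatorname{covol}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Torsion Points on Hyperelliptic Curves]
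      {On the Order of Torsion Points on Hyperelliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that the $abc$ inequality for algebraic numbers of bounded degree
  implies an analogue in genus~2 of the theorems of Mazur and Merel:
  a rational torsion point lying on a curve of genus~2 has order bounded in
  terms of the degree of the ground field. This bounds the least solution of
  a solvable polynomial Pell equation with a squarefree sextic coefficient.
  The same holds for hyperelliptic curves of any fixed genus with geometrically
  simple Jacobian. We also obtain the Lang-Silverman height inequality for
  points on hyperelliptic curves.
  The main step is unconditional. A determinant estimate shows that the
  multiples of a small point can be badly distributed at only a few primes.
  We apply it to the bad primes of the curve, including those at which the
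  Jacobian has good reduction, and to the ramified primes of the field of
  definition.
\end{abstract}

\maketitle


\section{Introduction}

Abel~\cite{Abel} was led by the problem of expressing hyperelliptic integrals
through logarithms to the polynomial Pell equation
\begin{equation} \label{eqn:pell}
  X^2 - D Y^2 = 1\,, \qquad X, Y \in K[x]\,, \quad Y \neq 0\,.
\end{equation}
Let $K$ be a number field and let $D \in K[x]$ be monic and squarefree of
degree $2g+2$. Then \eqref{eqn:pell} is solvable exactly when the difference of
the two points at infinity on $y^2 = D(x)$ has finite order~$n$ in the Jacobian,
and the least degree of~$X$ is then $n$ or~$2n$. For $g = 1$, the theorems of
Mazur~\cite{Mazur} and Merel~\cite{Merel} bound~$n$ in terms of~$[K:\Q]$.
To our knowledge no such bound has been proved for any $g \ge 2$, even for
sextics over~$\Q$. See Platonov~\cite{Platonov} for a survey and for examples.

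A bound would follow from the uniform boundedness conjecture for torsion on
abelian varieties. There are uniform bounds for the {\em number} of torsion
points on a curve \cite{Stoll,KRZB,Kuehne}, but they do not control the orders
of these points. Hindry and Silverman~\cite{HS} showed that Szpiro's conjecture,
a consequence of the $abc$ conjecture, bounds the torsion of elliptic curves and
implies Lang's conjectural lower bound for the canonical height.
Silverman~\cite{Silverman} extended Lang's conjecture to abelian varieties, and
Pazuki~\cite{PazukiSurf} proved some cases for abelian surfaces.

Recent papers of Looper and Yap~\cite{LY} and of Gao and Gu~\cite{GG} prove the
torsion conjecture and the Lang-Silverman conjecture over function fields of
characteristic zero. Over number fields, Gao and Gu deduce both from a Szpiro
conjecture for abelian varieties. As far as we know, this conjecture has not
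been derived from~$abc$, even for Jacobians of genus~2. The difficulty is that
$abc$ bounds the height of a hyperelliptic curve in terms of the bad primes of
the {\em curve}, and the Jacobian may have good reduction at most of them.
In this paper we overcome this difficulty for points that lie on the curve.

We need only a weak form of~$abc$. For an algebraic number $\alpha \neq 0, 1$,
let $\Rad(\alpha)$ be the product of the prime numbers that ramify
in~$\Q(\alpha)$ or lie below a place at which $\alpha$ or $1-\alpha$ is not a
unit. We write $h$ for the absolute logarithmic Weil height.

\medskip
\noindent $(\mathrm{ABC}_d)$ \
{\em There is a constant $\kappa > 0$ such that
$h(\alpha) \le \kappa\,(1 + \log \Rad(\alpha))$ for all algebraic numbers
$\alpha \neq 0, 1$ of degree at most~$d$.}
\medskip

For $d = 1$ this follows from the $abc$ inequality over~$\Q$, recently proved
and formally verified by Alp\"oge, Anonymous and Claude~\cite{AAC}; the version
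with exponent $12/11$ is quoted in~\cite[Sect.~1.3]{Wu}. For general~$d$ it
follows from Vojta's height inequality for points of bounded degree on curves,
applied to the point $(\alpha^{1/4}, (1-\alpha)^{1/4})$ on the Fermat quartic.
A proof of Vojta's inequality has been announced (see the introduction
of~\cite{Curvature}). We have not checked that proof, so we keep
$(\mathrm{ABC}_d)$ as an explicit hypothesis.

Let $P \mapsto P^-$ denote the hyperelliptic involution. If $W$ is a Weierstrass
point, then $[P - P^-] = 2[P - W]$, so the following results also apply to the
usual embedding of the curve into its Jacobian.

\begin{Theorem} \label{ThmTors}
  Assume $(\mathrm{ABC}_d)$ for all~$d$. For $g \ge 2$ and $d \ge 1$ there is a
  number $N(g,d)$ with the following property. Let $C$ be a hyperelliptic curve
  of genus~$g$ over a number field~$K$ of degree at most~$d$, with Jacobian~$J$,
  and let $P \in C(K)$. Suppose that $g = 2$ or that $J$ is geometrically simple.
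  If $[P - P^-]$ has finite order, then this order is at most~$N(g,d)$.
\end{Theorem}

\begin{Corollary} \label{CorPell}
  Assume $(\mathrm{ABC}_d)$ for all~$d$. Let $D \in K[x]$ be squarefree of
  degree $2g+2 \ge 6$. Suppose that $\deg D = 6$ or that the Jacobian of
  $y^2 = D(x)$ is geometrically simple. If \eqref{eqn:pell} has a solution, then
  it has one with $\deg X \le 2 N(g,[K:\Q])$.
\end{Corollary}

This also bounds the period of the continued fraction of~$\sqrt{D}$,
see~\cite{Berry}. The same method gives the Lang-Silverman inequality for points
on hyperelliptic curves. Here $\hh$ is the N\'eron-Tate height for a fixed
multiple of the theta divisor, and $h_F$ is the stable Faltings height.

\begin{Theorem} \label{ThmLS}
  Assume $(\mathrm{ABC}_d)$ for all~$d$. For $g \ge 2$ and $d \ge 1$ there is
  $c(g,d) > 0$ with the following property. Let $C$ be any hyperelliptic curve
  of genus~$g$ over a number field~$K$ of degree at most~$d$, with Jacobian~$J$.
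  If $P \in C(K)$ and the multiples of $[P - P^-]$ are Zariski dense in~$J$, then
  \[ \hh([P - P^-]) \ge c(g,d) \max\{1, h_F(J)\} \,. \]
\end{Theorem}

For curves over~$\Q$ whose Weierstrass points are all rational, the proofs of
these three statements use only $(\mathrm{ABC}_1)$. By~\cite{AAC}, they hold
in that case without any hypothesis.

The density condition in Thm.~\ref{ThmLS} cannot be replaced by the condition
that the point has infinite order. Take a monic squarefree quartic $D_0$ for
which \eqref{eqn:pell} has no solution, and consider the curves
$y^2 = D_0(x^2 - a)$ for large integers~$a$. Twice the difference of the points
at infinity is pulled back from the fixed curve $y^2 = D_0(x)$, so its height is
positive and independent of~$a$.

Our results stop short of the full torsion conjecture. We say nothing about
torsion points of~$J$ that do not come from the curve, and Thm.~\ref{ThmTors}
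remains open for non-simple Jacobians when $g \ge 3$. The constants are not
made explicit.

For the proofs, we first put all pairs $(C,P)$ into one family. This is done in
Sect.~\ref{S:Family}, where we also state our main unconditional result,
Thm.~\ref{ThmRad}. It says that a sufficiently general point of small height
forces the product of all bad and ramified primes to be very small.
Sect.~\ref{S:Back} collects the facts on abelian varieties that we need, and
Sect.~\ref{S:Rad} contains the proofs.

The principle that rational points are badly distributed at places of bad
reduction is taken from~\cite{HS,LY,GG}, and the part of Prop.~\ref{PropDet}
that concerns these places is a variant of results in those papers. We pass from
non-density statements to uniform bounds as in Holmes~\cite{Holmes}. What is new
is the treatment of places of good reduction. When the curve degenerates and its
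Jacobian does not, the class $[P - P^-]$ reduces into a proper factor of the
Jacobian. At a ramified prime, this class and one of its conjugates reduce into
a diagonal.


\section{Construction of the Family} \label{S:Family}

Fix $g \ge 2$. Let $M$ be the affine variety of tuples
$s = (\alpha_1, \dots, \alpha_{2g+2})$ with pairwise distinct entries and
$\alpha_1 = 0$, $\alpha_2 = 1$. Over~$M$ we have the family of smooth projective
curves
\[ C_s : y^2 = (x - \alpha_1) \cdots (x - \alpha_{2g+2}) \,. \]
The curve $C_s$ has the Weierstrass points $W_i = (\alpha_i, 0)$ and two points
$\infty_\pm$ at infinity, where $y/x^{g+1} = \pm 1$. We write $J_s$ for its
Jacobian and set
\[ R_s = [\infty_+ - \infty_-] \in J_s \,. \]

Let $\lambda$ be the principal polarisation of~$J_s$ and $\mathcal P$ the
Poincar\'e bundle. We put $\CL_s = (1,\lambda)^* \mathcal P^{\otimes 2}$. This
line bundle is symmetric, rigidified at the origin and algebraically equivalent
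to four times the theta divisor. Over an algebraically closed field it is
therefore the fourth power of an ample line bundle. Its construction commutes
with good reduction and with products of principally polarised abelian
varieties. We take $\hh$ to be the N\'eron-Tate height attached to~$\CL_s$.

Now let $C$ be a hyperelliptic curve of genus~$g$ over a number field~$K$, and
let $P \in C(K)$ with $P \neq P^-$. We choose the coordinate on the quotient
line so that $P$ maps to~$\infty$ and two Weierstrass points map to $0$ and~$1$.
This gives a point $s \in M(\Qbar)$ with
\begin{equation} \label{eqn:deg}
  [\Q(s):\Q] \le (2g+2)! \, [K:\Q]
\end{equation}
and an isomorphism $C \cong C_s$ over~$\Qbar$ that takes $[P - P^-]$ to~$R_s$.
If $K = \Q$ and all Weierstrass points are rational, then $s \in M(\Q)$.

A finite place of a number field containing~$\Q(s)$ is {\em regular} for~$s$ if
all differences $\alpha_i - \alpha_j$ with $i \neq j$ are units there. Let
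$\Irr(s)$ be the product of the prime numbers that lie below a place that is not
regular. Let $\Rad(s)$ be the product of the primes that divide~$\Irr(s)$ or
ramify in~$\Q(s)$. We call $s$ {\em $N$-degenerate} if there is an integer~$m$
with $1 \le m \le N$ such that $m R_s$ lies in a proper abelian subvariety
of~$J_s$ over~$\Qbar$. The zero subvariety is allowed here.

\begin{Theorem} \label{ThmRad}
  For $g \ge 2$, $d \ge 1$ and $\varepsilon > 0$ there is a number~$N$ such that
  \[ \log \Rad(s) \le \varepsilon h(s) + N \bigl(1 + \hh(R_s)\bigr) \]
  for every $s \in M(\Qbar)$ of degree at most~$d$ that is not $N$-degenerate.
\end{Theorem}

No form of $abc$ is used in the proof of this theorem.


\section{Background on Heights on Abelian Varieties} \label{S:Back}

In this section, $B$ is an abelian variety of dimension $b \ge 1$ over a number
field~$F$, and $\CL$ is a symmetric, rigidified, ample line bundle on~$B$. We
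put $\chi = h^0(\CL)$, so that $h^0(\CL^n) = \chi n^b$.

For a place $v$ of~$F$, let $|\cdot|_v$ extend the usual absolute value
on~$\Q_v$, let $\C_v$ be the completion of an algebraic closure of~$F_v$, and
put $d_v = [F_v:\Q_v]/[F:\Q]$. If $v$ lies above a prime~$p$ and has
uniformiser~$\pi_v$, we put $\ell_v = -\log |\pi_v|_v$. Then
\begin{equation} \label{eqn:logp}
  \log p \le [F:\Q] \, d_v \ell_v \,.
\end{equation}


\subsection{Canonical Metrics} \label{SS:Metric}

We refer to~\cite[Sect.~9.5]{BG} for the following. At each place~$v$ there is a
{\em canonical metric} $\|\cdot\|_v$ on~$\CL$ over~$B(\C_v)$. The rigidified
isomorphisms $[q]^* \CL \cong \CL^{q^2}$ are isometries for it. If
$t_0, \dots, t_e$ are sections without a common zero, then
$\log \max_i \|t_i(x)\|_v$ is bounded on~$B(\C_v)$. For $x \in B(F)$ and any
nonzero element $\tau$ of the fibre~$x^* \CL$ we have
\begin{equation} \label{eqn:height}
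  \hh(x) = - \sum_v d_v \log \|\tau\|_v \,.
\end{equation}
We write $\|f\|_{v,\sup}$ for the supremum of $\|f(x)\|_v$ over~$B(\C_v)$.

If $B$ has good reduction~$\bar B$ at~$v$, then $\CL$ extends to a rigidified
ample line bundle on the N\'eron model, and this extension induces the canonical
metric. Every section of the reduction~$\bar\CL$ lifts to the model, because
$H^1(\bar B, \bar\CL) = 0$. Since $\bar B$ is geometrically integral, the
supremum norm is multiplicative on sections of the powers of~$\CL$.


\subsection{Theta Groups} \label{SS:Theta}

The {\em theta group} of~$\CL^n$ consists of the pairs $(a, \phi)$, where
$a \in B(\Qbar)$ and $\phi$ is an isomorphism from~$\CL^n$ to its pull-back
under translation by~$a$. It is a central extension of a finite group
by~$\Qbar^\times$, and it acts irreducibly on $H^0(B_{\Qbar}, \CL^n)$,
see~\cite[\S 1]{Mumford}. This gives bases whose norms do not grow with~$n$.

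\begin{Lemma} \label{LemmaBasis}
  Let $t$ be a nonzero section of~$\CL$ and let $n = q^2$. Then
  $H^0(B_{\Qbar}, \CL^n)$ has a basis consisting of sections~$f$ such that
  $\|f\|_{v,\sup} = \|t\|_{v,\sup}$ for every place~$v$ and every
  $F$-embedding $\Qbar \to \C_v$.
\end{Lemma}

\begin{proof}
  The section $[q]^* t$ of~$\CL^n$ has the required norms. Every element of the
  theta group is a scalar multiple of an element of finite order, so the images
  of~$[q]^* t$ under the elements of finite order span the space. It remains to
  see that such an element $(a,\phi)$ acts isometrically.

  Let $j$ be the order of~$a$. The metrised line bundle
  $\CL^{n j^2} \cong [j]^* \CL^n$ is isometric to its pull-back under translation
  by~$a$, and $\phi^{\otimes j^2}$ is a constant multiple of this isometry. So
  $\phi$ multiplies the metric by a constant. This constant is~$1$ because
  $(a,\phi)$ has finite order.
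\end{proof}


\subsection{Uniformisation} \label{SS:Unif}

Suppose that $B$ has semistable reduction at~$v$, with toric rank $\rho \ge 1$.
After an unramified extension of~$F_v$, which does not change~$\ell_v$, the
reduction is split. Then there are an extension~$\tilde B$ of an abelian
variety~$B_0$ with good reduction by a split torus of dimension~$\rho$, and a
lattice $\Lambda \subset \tilde B(F_v)$, such that
\[ B(F_v) = \tilde B(F_v)/\Lambda \qquad\text{and}\qquad
   B(\C_v) = \tilde B(\C_v)/\Lambda \,. \]
Let $\Xi$ be the character group of the torus and put $V = \Hom(\Xi, \R)$.
We use the following standard facts; see \cite{BL,FRSS} for the uniformisation
and the Fourier expansions, and \cite[Sect.~4]{Gubler} for the canonical metric.

\begin{enumerate}
  \item The valuation defines a homomorphism $\trop : \tilde B(\C_v) \to V$ with
        dense image. It maps $\tilde B(F_v)$ into $\ell_v \Xi^*$, where
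        $\Xi^* = \Hom(\Xi,\Z)$, and it identifies $\Lambda$ with a full lattice
        in~$V$.
  \item The pull-back of~$\CL$ to~$\tilde B$ comes from an ample line
        bundle~$\CH$ on~$B_0$. The polarisation defines a Euclidean inner product
        on~$V$. Using it to view $\Xi$ as a lattice in~$V$, with dual
        lattice~$\Xi^*$, we have $\Lambda \subset \Xi$. The index
        $\delta = (\Xi : \Lambda)$ satisfies $\chi = \delta\, h^0(\CH)$.
  \item A section $f$ of~$\CL^n$ over~$\C_v$ has Fourier coefficients $f_u$ for
        $u \in \Xi$. Each $f_u$ depends linearly on~$f$ and is a section of a
        line bundle on~$B_0$ algebraically equivalent to~$\CH^n$. There is a
        function $Q(\xi) = \frac12 |\xi - \xi_0|^2 + \text{const}$ on~$V$,
        independent of $f$ and~$n$, such that for all $\xi$ in the image
        of~$\trop$,
        \[ \sup_{\trop(z) = \xi} \|f(z)\|_v
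             = \max_{u \in \Xi} \, \|f_u\|_{v,\sup}
               \exp\bigl(-\langle u, \xi \rangle - n Q(\xi)\bigr) \,. \]
\end{enumerate}

As a function of~$\xi$, the term indexed by~$u$ in the last formula is a
constant times $\exp(-|u + n(\xi - \xi_0)|^2/(2n))$. The term is at most
$\|f\|_{v,\sup}$ on a dense subset of~$V$, so the constant is at most
$\|f\|_{v,\sup}$ as well. For $f \neq 0$ and $\trop(z) = \xi$ we obtain
\begin{equation} \label{eqn:gauss}
  \|f(z)\|_v \le \|f\|_{v,\sup} \,
     \max_{u \,:\, f_u \neq 0}
       \exp\Bigl(-\frac{|u + n(\xi - \xi_0)|^2}{2n}\Bigr) \,.
\end{equation}


\section{Bounding the Radical} \label{S:Rad}

We first prove an estimate for arbitrary families of abelian varieties, and then
apply it to the family of Sect.~\ref{S:Family} and to its square.

Let $B$, $\CL$ and~$F$ be as in Sect.~\ref{S:Back}, and let $R \in B(F)$. We
call a finite place~$v$ of~$F$ {\em thin} for $(B,\CL,R)$ if one of the
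following holds.
\begin{itemize}
  \item[(a)] The reduction of $B$ at~$v$ is semistable and not good.
  \item[(b)] The reduction is good, and some nonzero section of~$\bar\CL$
             vanishes at all multiples of the reduction~$\bar R$.
\end{itemize}
In~(b) it does not matter whether the section is defined over the residue field
or over its algebraic closure. At a thin place, many sections of a high power
of~$\CL$ are small at all multiples of~$R$.

\begin{Lemma} \label{LemmaLocal}
  For every integer $A \ge 1$ there is $n_0 = n_0(A,b,\chi)$ with the following
  property. Let $v$ be thin for $(B,\CL,R)$, and suppose that $\CL$ has sections
  $t_0, \dots, t_e$ with
  \[ \bigl|\log \max_i \|t_i(x)\|_v\bigr| \le A \ell_v
     \qquad \text{for all $x \in B(\C_v)$.} \]
  Then for $n \ge n_0$ there is a subspace $H_v \subset H^0(B_{\C_v}, \CL^n)$ of
  dimension at least $\frac12 \chi n^b$ such that
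  \[ \|f(x)\|_v \le \exp(-A \ell_v) \, \|f\|_{v,\sup}
     \qquad \text{for all $f \in H_v$ and $x \in \Z R$.} \]
\end{Lemma}

\begin{proof}
  In case~(b), we lift the given section to a section~$t$ on the N\'eron model.
  Then $\|t\|_{v,\sup} = 1$, and $\|t(x)\|_v \le \exp(-\ell_v)$ for $x \in \Z R$.
  We take $H_v = t^A \cdot H^0(B_{\C_v}, \CL^{n-A})$. The inequality follows from
  the multiplicativity of the supremum norm. The dimension is $\chi (n-A)^b$,
  which is large enough when $n$ is large.

  In case~(a), we use the notation of Sect.~\ref{SS:Unif}. We first bound the
  lattice~$\Xi$ from both sides. If $0 \neq u \in \Xi$, then
  $\delta u \in \Lambda \subset \ell_v \Xi^*$, so $\langle \delta u, u \rangle$
  is a positive multiple of~$\ell_v$. Hence
  \begin{equation} \label{eqn:min}
    |u|^2 \ge \ell_v/\delta \ge \ell_v/\chi \,.
  \end{equation}
  On the other hand, for every~$z$ there is an~$i$ with $t_i \neq 0$ and
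  $\|t_i(z)\|_v \ge \exp(-2A\ell_v) \|t_i\|_{v,\sup}$. By~\eqref{eqn:gauss} with
  $n = 1$, every point of a dense subset of~$V$ is within distance
  $2\sqrt{A \ell_v}$ of~$\Xi$. So the Voronoi cell of~$\Xi$ lies in a cube of
  side $4\sqrt{A \ell_v}$, and
  \[ (\ell_v \Xi^* : \Lambda)
       = \frac{\delta \covol(\Xi)^2}{\ell_v^\rho} \le \delta \, (16 A)^\rho \,. \]

  We fix representatives $\xi$ for $\ell_v \Xi^*/\Lambda$. Let $H_v$ consist of
  the sections~$f$ such that $f_u = 0$ whenever
  $|u + n(\xi - \xi_0)|^2 < 2 n A \ell_v$ for one of these~$\xi$. Every point
  of~$B(F_v)$ has a lift~$z$ for which $\trop(z)$ is one of the representatives,
  so the inequality follows from~\eqref{eqn:gauss}.

  By~\eqref{eqn:min} and a comparison of volumes of balls, each~$\xi$ accounts
  for at most $(1 + \sqrt{8 n A \chi})^\rho$ indices~$u$. Each $f_u$ lies in a
  space of dimension $n^{b-\rho} h^0(\CH)$. Since $\delta\, h^0(\CH) = \chi$, the
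  codimension of~$H_v$ is at most
  \[ \chi n^b \left(\frac{16 A \,(1 + \sqrt{8 n A \chi})}{n}\right)^{\rho} . \]
  As $\rho \ge 1$, this is at most $\frac12 \chi n^b$ when $n$ is large in terms
  of $A$ and~$\chi$.
\end{proof}

We now combine these local estimates by applying the product formula to a
determinant. The gain in Lemma~\ref{LemmaLocal} can be made as large as we like,
while Lemma~\ref{LemmaBasis} keeps the loss per row proportional to the height,
with a factor independent of~$n$.

\begin{Proposition} \label{PropDet}
  Let $S$ be a geometrically integral locally closed subvariety of an affine
  space over a number field~$k$. Let $B \to S$ be an abelian scheme of relative
  dimension $b \ge 1$. Let $\CL$ be a symmetric rigidified line bundle on~$B$
  that is the fourth power of an ample line bundle on the geometric generic
  fibre. Let $R \in B(S)$ be a section whose multiples are Zariski dense in the
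  generic fibre.

  Given $d \ge 1$ and $\varepsilon > 0$, there are a dense open subset
  $U \subset S$ and a constant~$\kappa_1$ such that for all $F \supset k$ with
  $[F:\Q] \le d$ and all $s \in U(F)$,
  \[ \sum_p \log p \le \varepsilon h(s) + \kappa_1 \bigl(1 + \hh(R_s)\bigr) \,. \]
  The sum is over the primes below a place of~$F$ that is thin for
  $(B_s, \CL_s, R_s)$.
\end{Proposition}

\begin{proof}
  On the generic fibre, $\CL$ is very ample and normally generated
  \cite[Thm.~7.3.1]{BiLa}. Let $t = (t_0, \dots, t_e)$ be a basis of its
  sections. By normal generation and the Nullstellensatz, there are an integer
  $\nu \ge 4$, forms $\Phi_i$ of degree~$4$ and forms $\Psi_{ij}$ of
  degree $\nu - 4$ over~$k(S)$ with
  \[ [2]^* t_i = \Phi_i(t) \qquad\text{and}\qquad
     t_i^\nu = \sum_j \Psi_{ij}(t) \Phi_j(t) \,. \]
  We shrink~$S$ so that the $t_i$ form a basis of the sections of a very ample
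  line bundle on every fibre, and so that all coefficients of these forms are
  quotients of polynomials whose denominators do not vanish on~$S$.

  For $s \in S(F)$, let $\gamma_v$ be the logarithm of the maximum of~$1$ and the
  $v$-adic absolute values of these coefficients at~$s$. If $v$ is infinite, we
  add the logarithm of the total number of terms of the forms. Then
  \begin{equation} \label{eqn:gamma}
    \gamma_v \ge 0 \qquad\text{and}\qquad
    \sum_v d_v \gamma_v \le \kappa_0 \bigl(1 + h(s)\bigr) \,,
  \end{equation}
  where $\kappa_0 > 0$ does not depend on $s$ or~$F$. Put
  $\mu(x) = \log \max_i \|t_i(x)\|_v$. The two identities above give
  $|\mu(2x) - 4\mu(x)| \le \gamma_v$. Since $\mu$ is bounded, it follows that
  \begin{equation} \label{eqn:mu}
    |\mu(x)| \le \gamma_v \qquad \text{for all $x \in B_s(\C_v)$.}
  \end{equation}

  We now choose an integer $A \ge 3 d \kappa_0/\varepsilon$, and then a square
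  $n \ge n_0(A,b,\chi)$. Put $r = \chi n^b$. No nonzero section of~$\CL^n$ on the
  generic fibre vanishes at all multiples of~$R$. So there are integers
  $m_1, \dots, m_r$ such that evaluation at $m_1 R, \dots, m_r R$ is injective on
  the $r$-dimensional space of these sections. The direct image of~$\CL^n$ is
  locally free and commutes with base change, so the same holds on all fibres
  over a dense open subset $U \subset S$.

  Let $s \in U(F)$. Lemma~\ref{LemmaBasis} and~\eqref{eqn:mu} give a basis
  $f_1, \dots, f_r$ of the sections of~$\CL_s^n$ with
  $\|f_i\|_{v,\sup} \le \exp(\gamma_v)$ at all places. The basis is defined over
  a finite extension of~$F$. The estimates below hold at every place of this
  extension above~$v$, and the weights of these places add up to~$d_v$, so we
  omit the extension from the notation. The determinant
  \[ \Delta = \det\bigl(f_i(m_j R_s)\bigr)_{1 \le i,j \le r}
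       \in \bigotimes_{j=1}^r (m_j R_s)^* \CL_s^n \]
  is nonzero. By~\eqref{eqn:height},
  \begin{equation} \label{eqn:prod}
    \sum_v d_v \log \|\Delta\|_v = - \kappa_2 \hh(R_s) \,, \qquad
    \text{where } \kappa_2 = n (m_1^2 + \dots + m_r^2) \,.
  \end{equation}
  We have $\log \|\Delta\|_v \le r \gamma_v$ at the finite places and
  $\log \|\Delta\|_v \le r \gamma_v + \log r!$ at the infinite ones.

  Let $\Sigma$ be any finite set of thin places with $\gamma_v \le A \ell_v$.
  For $v \in \Sigma$, Lemma~\ref{LemmaLocal} provides a subspace~$H_v$. Let $\CO$
  be the valuation ring of~$\C_v$. The intersection of~$H_v$ with
  $\CO f_1 + \dots + \CO f_r$ is a direct summand of this module, because the
  quotient is finitely generated and torsion-free. After a change of basis in
  $\operatorname{GL}_r(\CO)$ we may therefore assume that at least $r/2$ of
  the~$f_i$ lie in~$H_v$. Such a change preserves $\|\Delta\|_v$ and the bounds
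  on~$\|f_i\|_{v,\sup}$. Hence
  \[ \log \|\Delta\|_v \le r \gamma_v - \tfrac12 r A \ell_v
     \qquad \text{for $v \in \Sigma$.} \]
  Inserting these bounds into~\eqref{eqn:prod} and using~\eqref{eqn:gamma}, we
  find
  \[ \sum_{v \in \Sigma} d_v \ell_v
       \le \frac{2 \kappa_0}{A} \bigl(1 + h(s)\bigr)
           + \frac{2}{r A} \bigl(\log r! + \kappa_2 \hh(R_s)\bigr) \,. \]
  By~\eqref{eqn:gamma} again, the sum of $d_v \ell_v$ over the places with
  $\gamma_v > A \ell_v$ is at most $\kappa_0 (1 + h(s))/A$. The claim now follows
  from~\eqref{eqn:logp} and the choice of~$A$.
\end{proof}

We return to the curves~$C_s$. The next lemma is the step that uses the fact
that $R_s$ comes from a single point of the curve.

\begin{Lemma} \label{LemmaThin}
  Let $s \in M(F)$, and let $v \nmid 2$ be a finite place of~$F$ at which $J_s$
  has semistable reduction. If $v$ is not regular for~$s$, then $v$ is thin for
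  $(J_s, \CL_s, R_s)$.
\end{Lemma}

\begin{proof}
  We may assume that $J_s$ has good reduction~$\bar J$, and we may work over the
  maximal unramified extension of~$F_v$. Let $\CC$ be the minimal regular model
  of~$C_s$. It is semistable \cite[Thm.~2.4]{DM}, and its special fibre is a tree
  of smooth curves. As a principally polarised abelian variety, $\bar J$ is the
  product of the Jacobians of the components, see~\cite[Ch.~9]{BLR}. The
  hyperelliptic involution extends to~$\CC$.

  Suppose first that $\CC$ is smooth. Its quotient by the involution is a
  projective line over the valuation ring, and the branch points have distinct
  reductions because $v \nmid 2$. If the image of~$\infty_+$ reduced to yet
  another point, then $x$ would be a coordinate on this line, since it takes the
  values $0$, $1$, $\infty$ on three disjoint sections. Then $v$ would be regular.
  So $\infty_+$ and~$\infty_-$ reduce to the same Weierstrass point, and
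  $\bar R_s = 0$. As $h^0(\bar\CL_s) \ge 2$, some nonzero section vanishes there.

  Suppose now that $\CC$ is not smooth. Then the tree has at least two ends, and
  by minimality each end has positive genus. The involution acts as $-1$
  on~$\bar J$, so it preserves every component of positive genus. The section
  $\infty_+$ meets only one component. We choose an end~$Z$ that it does not
  meet; then $\infty_-$ does not meet~$Z$ either.

  The reduction of~$R_s$ is represented by $\infty_+ - \infty_- + E$, where $E$
  is a vertical divisor chosen to make the degree on every component zero. The
  restriction of this class to~$Z$ is a multiple of the only node on~$Z$. It has
  degree zero, so it is trivial. Writing $\bar J = \Jac(Z) \times J'$, we see
  that all multiples of~$\bar R_s$ lie in $\{0\} \times J'$. The line
  bundle~$\bar\CL_s$ is the exterior product of the corresponding line bundles on
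  the two factors. We obtain the required section by multiplying a nonzero
  section on~$\Jac(Z)$ that vanishes at~$0$ by any nonzero section on~$J'$.
\end{proof}

\begin{Lemma} \label{LemmaIrr}
  Given $d \ge 1$ and $\varepsilon > 0$, there is $N$ such that
  \[ \log \Irr(s) \le \varepsilon h(s) + N \bigl(1 + \hh(R_s)\bigr) \]
  for every $s \in M(\Qbar)$ of degree at most~$d$ that is not $N$-degenerate.
\end{Lemma}

\begin{proof}
  The assertion becomes weaker as $N$ increases. By Noetherian induction it is
  enough to prove it for the points of a dense open subset of each irreducible
  closed subvariety $S \subset M_{\Qbar}$, with $N$ depending on~$S$. Let $k$ be
  a number field over which $S$ is defined, and consider the Zariski closure
  of~$\Z R$ in the generic fibre of~$J$ over~$S$.

  If this closure is not the whole fibre, then its identity component is a proper
  abelian subvariety containing $m R$ for some $m \ge 1$. It extends to an
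  abelian subscheme over a dense open subset of~$S$. All points of this subset
  are $m$-degenerate, so there is nothing to prove.

  Otherwise we apply Prop.~\ref{PropDet} with $F = k(s, J_s[12])$. The degree
  of~$F$ is bounded in terms of $k$, $d$ and~$g$, and $J_s$ is semistable
  over~$F$ by Raynaud's criterion \cite[Exp.~IX, 4.7]{SGA7}. By
  Lemma~\ref{LemmaThin}, every odd prime dividing~$\Irr(s)$ lies below a thin
  place. The prime~$2$ contributes only a constant.
\end{proof}

It remains to deal with the ramified primes. At such a prime, $s$ is congruent
to one of its conjugates, unless the prime already divides~$\Irr(s)$. For
distinct $s, s' \in M(\Qbar)$, we therefore let $\Con(s,s')$ be the product of
the primes below a place~$v$ of~$\Q(s,s')$ such that $v$ is regular for~$s$ and
$s \equiv s' \bmod v$.

\begin{Lemma} \label{LemmaCon}
  Given $d \ge 1$ and $\varepsilon > 0$, there is $N$ such that
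  \[ \log \Con(s,s') \le \varepsilon \bigl(h(s) + h(s')\bigr)
        + N \bigl(1 + \hh(R_s) + \hh(R_{s'})\bigr) \]
  whenever $s \neq s'$ both have degree at most~$d$ and neither is
  $N$-degenerate.
\end{Lemma}

\begin{proof}
  As before, it suffices to treat a dense open subset of an irreducible closed
  subvariety $S \subset (M \times M)_{\Qbar}$. Over~$S$ we have two Jacobians
  $J$, $J'$ with sections $R$,~$R'$ and line bundles $\CL$,~$\CL'$. Let $B$ be
  the identity component of the Zariski closure of $\Z (R,R')$ in the generic
  fibre of $J \times J'$, and choose an even integer $m > 0$ with $m(R,R') \in B$.
  The multiples of $m(R,R')$ are dense in~$B$. We shrink~$S$ so that $B$ extends
  to an abelian subscheme.

  Let $\varphi : B \to J$ and $\varphi' : B \to J'$ be the projections. If one of
  them is not surjective on the generic fibre, then $s$ or~$s'$ is $m$-degenerate
  on a dense open subset of~$S$. So we may assume that both are surjective on all
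  fibres. If they are isogenies, we replace $m$ by a multiple that is divisible
  by their degrees. In either case, if $\varphi$ or~$\varphi'$ has nontrivial
  kernel on a fibre, then this kernel contains a nonzero point killed by~$m$.

  Let $(s,s') \in S(F)$ with $s \neq s'$. Let $v \nmid m$ be a place of~$F$ that
  is regular for~$s$, with $s \equiv s' \bmod v$. We claim that $v$ is thin for
  the fibre of $(B, (\CL \boxtimes \CL')|_B, m(R,R'))$ at~$(s,s')$. The lemma
  follows from this claim and Prop.~\ref{PropDet}, since the height of the point
  is $m^2 (\hh(R_s) + \hh(R_{s'}))$ and the primes dividing~$m$ contribute only a
  constant.

  To prove the claim, we note that $C_s$ and~$C_{s'}$ reduce to the same smooth
  curve, with the same labelling of the points $W_i$ and~$\infty_\pm$. So $J_s$
  and~$J_{s'}$ have the same reduction $(\bar J, \bar\CL)$, and
  $\bar R_s = \bar R_{s'}$. The fibre of~$B$ has good reduction too, and we get
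  two homomorphisms $\bar\varphi, \bar\varphi' : \bar B \to \bar J$. They agree
  on all multiples of the reduction of $m(R_s,R_{s'})$. Suppose that
  $\bar\varphi \neq \bar\varphi'$. Since $\bar\CL$ is very ample, it has sections
  $t$, $t'$ such that
  \[ \bar\varphi^* t \otimes \bar\varphi'^* t'
       - \bar\varphi^* t' \otimes \bar\varphi'^* t \neq 0 \,. \]
  This section vanishes wherever $\bar\varphi$ and~$\bar\varphi'$ agree, so $v$
  is thin.

  We finish by showing that $\bar\varphi = \bar\varphi'$ is impossible. Assume
  that it holds. Reduction is injective on $m$-torsion. So an $m$-torsion point
  in the kernel of~$\varphi$ is also in the kernel of~$\varphi'$, and is
  therefore zero. By the choice of~$m$, the map $\varphi$ is an isomorphism on
  our fibre, and so is~$\varphi'$. The isomorphism
  $\psi = \varphi' \varphi^{-1} : J_s \to J_{s'}$ reduces to the identity.
  Reduction is injective on homomorphisms, so $\psi$ respects the principal
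  polarisations. Writing $W'_i$ for the Weierstrass points of~$C_{s'}$, we see
  that the points
  \[ \psi(R_s) - R_{s'} \qquad\text{and}\qquad
     \psi([W_i - W_j]) - [W'_i - W'_j] \]
  are killed by~$m$ and reduce to zero. Hence they are zero.

  By Torelli's theorem \cite[Thm.~12.1]{Milne}, $\psi$ is induced by an
  isomorphism $\theta : C_s \to C_{s'}$ over~$\Qbar$; the sign in that theorem is
  absorbed by the hyperelliptic involution. On a hyperelliptic curve of genus at
  least~2, a relation $[P_1 - P_2] = [P_3 - P_4] \neq 0$ implies that
  $(P_3,P_4)$ is $(P_1,P_2)$ or $(P_2^-,P_1^-)$. It follows that
  $\theta(\infty_+) = \infty_+$, and that $\theta$ maps $\{W_i,W_j\}$ to
  $\{W'_i,W'_j\}$ for all $i \neq j$. Thus $\theta(W_i) = W'_i$ for all~$i$. The
  automorphism of~$\BP^1$ induced by~$\theta$ fixes $0$, $1$ and~$\infty$, so it
  is the identity. This gives $s = s'$, a contradiction.
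\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmRad}]
  Let $p \nmid \Irr(s)$ be a prime that ramifies in~$\Q(s)$. There are a place
  $v \mid p$ of the Galois closure of~$\Q(s)$ and an element~$\sigma$ of its
  inertia group such that $\sigma(s) \neq s$. The place~$v$ is regular for~$s$,
  so the $\alpha_i$ are integral at~$v$ and $\sigma(s) \equiv s \bmod v$.
  Therefore $\Rad(s)$ divides
  \[ \Irr(s) \prod_{s'} \Con(s,s') \,, \]
  where $s'$ runs through the at most $d-1$ conjugates of~$s$ other than~$s$.
  For each of them $h(s') = h(s)$ and $\hh(R_{s'}) = \hh(R_s)$, and $s'$ is
  $N$-degenerate if and only if $s$ is. We conclude by applying
  Lemmas \ref{LemmaIrr} and~\ref{LemmaCon} with $\varepsilon/(2d)$ in place
  of~$\varepsilon$.
\end{proof}

The $abc$ inequality enters only in the following step.

\begin{Proposition} \label{PropHeight}
  Let $d \ge 1$ and assume $(\mathrm{ABC}_d)$. Then there are $N$ and $c > 0$,
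  depending only on $g$ and~$d$, such that
  \[ \hh(R_s) \ge c \bigl(1 + h(s)\bigr) \]
  for every $s \in M(\Qbar)$ of degree at most~$d$ that is not $N$-degenerate.
\end{Proposition}

\begin{proof}
  For $i \ge 3$ we have $\alpha_i = \alpha_i - \alpha_1$ and
  $1 - \alpha_i = \alpha_2 - \alpha_i$, so $\Rad(\alpha_i)$ divides~$\Rad(s)$.
  Hence
  \[ h(s) \le \sum_{i=3}^{2g+2} h(\alpha_i)
          \le 2 g \kappa \bigl(1 + \log \Rad(s)\bigr) \,. \]
  We apply Thm.~\ref{ThmRad} with $\varepsilon = 1/(4 g \kappa)$. This gives $N$
  and~$\kappa_3$ such that $1 + h(s) \le \kappa_3 (1 + \hh(R_s))$ unless $s$ is
  $N$-degenerate. If moreover $1 + h(s) \ge 2 \kappa_3$, then
  $\hh(R_s) \ge (1 + h(s))/(2 \kappa_3)$.

  By Northcott's theorem only finitely many points~$s$ remain. We enlarge~$N$ so
  that those for which $R_s$ is torsion become $N$-degenerate. The others have
  $\hh(R_s) > 0$ and are covered by taking $c$ small enough.
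\end{proof}

The results stated in the introduction follow from this.

\begin{proof}[Proof of Thm.~\ref{ThmLS}]
  Let $s$ be the point attached to $(C,P)$ in Sect.~\ref{S:Family}. Its degree is
  bounded by~\eqref{eqn:deg}. The multiples of~$R_s$ are dense, so $s$ is not
  $N$-degenerate for any~$N$, and Prop.~\ref{PropHeight} applies. It remains to
  note that $h_F(J_s)$ is at most a constant times $1 + h(s)$. This holds because
  $s \mapsto J_s$ is a morphism to the moduli space of principally polarised
  abelian varieties, on which $h_F$ is bounded above by a linear function of an
  ample Weil height, see~\cite{PazukiTheta}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmTors} and Cor.~\ref{CorPell}]
  We may assume that $P \neq P^-$, and we take $s$ as before. Since
  $\hh(R_s) = 0$, Prop.~\ref{PropHeight} shows that $m [P - P^-]$ lies in a
  proper abelian subvariety $E \subset J_{\Qbar}$ for some $m \ge 1$ bounded in
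  terms of $g$ and~$d$. If $E = 0$, we are done. This is always the case when
  $J$ is geometrically simple.

  Otherwise $g = 2$ and $E$ is an elliptic curve. It is the image of an
  endomorphism of~$J_{\Qbar}$, so it is defined over $K' = K(J[3])$
  by~\cite{Silverberg}. We have $[K':\Q] \le 3^{16} d$ and
  $m [P - P^-] \in E(K')$. By Merel's theorem~\cite{Merel}, the torsion subgroup
  of~$E(K')$ has order bounded in terms of~$[K':\Q]$. This proves the theorem.

  If \eqref{eqn:pell} has a solution, then the leading coefficient of~$D$ is a
  square, so the points at infinity on $y^2 = D(x)$ are $K$-rational. The divisor
  of $X + Y y$ is a nonzero multiple of $\infty_+ - \infty_-$. By the theorem,
  this class has order $n \le N(g,[K:\Q])$. A function over~$K$ with divisor
  $n(\infty_+ - \infty_-)$ has the form $X_0 + Y_0 y$, where $\deg X_0 = n$ and
  $X_0^2 - D Y_0^2 = a \in K^\times$. Then $(X_0 + Y_0 y)^2/a$ gives a solution
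  of~\eqref{eqn:pell} with $\deg X = 2n$.
\end{proof}


\end{document}
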